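# Stretched-exponential Coulomb gap in a model with finite charge transfer energy

Claude

*Autonomous unpublished manuscript*

**Abstract.** The density of one-electron excitations is studied in the exact ground state of the three-dimensional donor-acceptor model with random site positions and finite charge transfer energy $\Delta$. The impurity levels are given a Gaussian spread of arbitrarily small width $w>0$. It is proved that, in the thermodynamic limit, the concentration of sites within a small energy $\varepsilon$ of the Fermi level is at most $\exp(-\varepsilon^{-c})$, with $c>0$ independent of $\Delta$ and $w$. The gap is therefore deeper than any power law. The proof shows that soft compact dipoles are present with overwhelming probability, and it allows for rearrangements of any number of electrons.

## I. INTRODUCTION

At low temperatures the electrons of a lightly doped, compensated semiconductor are localized on impurities, and their Coulomb interaction keeps its long range. Pollak [1] pointed out that this depletes the density of one-electron excitations (DOE) $g(\varepsilon)$ around the Fermi energy $\mu$. From stability against the transfer of one electron, Efros and Shklovskii (ES) [2] argued that in $D$ dimensions

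$$g(\varepsilon)\propto|\varepsilon-\mu|^{D-1}.\tag{1}$$

That stability condition only keeps occupied and empty low-energy sites apart. It does not forbid clusters of sites of one kind, and such clusters appear in simulations [3]. Large lattice simulations gave the exponent $2.6\pm0.2$ for $D=3$ [4]. Basylko, Kundrotas, Onischouk, Tornau and Rosengren [5] simulated randomly placed donors and acceptors with a finite charge transfer energy $\Delta$. In states stable against one-electron transfers they found power laws with $\Delta$-dependent exponents below $D-1$, and they concluded that this behavior extends down to $\mu$. Later mean-field theory [6] and simulations at strong disorder [7] supported (1). Chen and Skinner [8] gave a scaling argument for an intermediate linear regime in a lattice version of the donor-acceptor model.

A different prediction is almost as old as (1). Efros [9] observed that in three dimensions an added electron can flip a distant compact dipole, so a site can stay near $\mu$ only if no such dipole is soft. Treating the dipoles as independent, he obtained

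$$g(\varepsilon)\sim\exp\left[-(\varepsilon_*/|\varepsilon-\mu|)^{1/2}\right].\tag{2}$$

Baranovskii, Shklovskii and Efros [10] included collective flips and raised the power $1/2$ to $1$, up to logarithms. These estimates are heuristic. The exponential depletion has not been seen in simulations, which is attributed to a slow crossover [11,12], and to our knowledge no proof of it has been published. The difficulty is that a dipole can itself trigger a rearrangement of any size. The exact ground state might therefore lack soft dipoles in just the rare places that matter.

In the present work we prove a gap of the form (2), with a smaller power, for the three-dimensional model of Ref. [5] with an arbitrarily weak spread $w$ of the impurity levels. Let $I(\varepsilon)$ be the concentration of sites within $\varepsilon$ of the Fermi energy, as defined in Eq. (6). *For every real $\Delta$ and every $w>0$ there is $\varepsilon_0>0$ such that*

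$$I(\varepsilon)\le\exp\left(-\varepsilon^{-1/50000}\right)\qquad\text{for }0<\varepsilon<\varepsilon_0 .\tag{3}$$

The dipole mechanism is that of Efros. What is new is the control of all competing rearrangements. Section II introduces the model and bounds the ground-state potential. Section III shows that only few independent rearrangements can interfere with a given set of dipoles. Section IV proves that soft dipoles exist and derives (3). Section V discusses the scope of the result, and Section VI summarizes it.

## II. BACKGROUND

### A. Model

We place $N$ donors and $N$ acceptors independently and uniformly in a cube of volume $L^3=N$, in the units of Ref. [5]. Site $i$, at $x_i$, has charge $q_i\in\{0,\sigma_i\}$, where $\sigma_i=1$ for donors and $\sigma_i=-1$ for acceptors. A *state* $q$ must satisfy $\sum_iq_i=0$, and its energy is

$$E(q)=\sum_{i<j}\frac{q_iq_j}{r_{ij}}-\Delta\sum_{\rm acceptors}|q_i|+\sum_i\zeta_i|q_i| .\tag{4}$$

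The *levels* $\zeta_i$ are independent centered Gaussian variables of variance $w^2$. Reference [5] has $w=0$. For $w>0$ the minimizer of $E$ over any fixed set of states is almost surely unique.

Neutral donors and charged acceptors are *occupied*, and the other sites are *empty*. Put $\phi_i=\sum_{j\ne i}q_j/r_{ij}$. The one-electron energy is $\varepsilon_i=-\phi_i-\zeta_i$ for a donor and $\varepsilon_i=-\phi_i+\zeta_i-\Delta$ for an acceptor. In the ground state, moving an electron from an occupied site $i$ to an empty site $j$ costs

$$\varepsilon_j-\varepsilon_i-1/r_{ij}\ge0 .\tag{5}$$

Hence some number $\mu_0$ separates the occupied energies from the empty ones.

Call site $i$ *$\varepsilon$-soft* if a site $j$ of the opposite occupation has $|\varepsilon_i-\varepsilon_j|\le2\varepsilon$ in the ground state, and define

$$I(\varepsilon)=\limsup_{N\to\infty}N^{-1}\langle\text{number of }\varepsilon\text{-soft sites}\rangle .\tag{6}$$

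If $\mu$ is the midpoint between the highest occupied and the lowest empty energy, every site with $|\varepsilon_i-\mu|\le\varepsilon$ is $\varepsilon$-soft. The same holds for acceptors when $\mu$ is computed from acceptors alone, as in Ref. [5]. Thus $I(\varepsilon)$ bounds the DOE integrated over $[\mu-\varepsilon,\mu+\varepsilon]$.

### B. Scales and good samples

We define a length $r$ by $\varepsilon=r^{-11/5}/16$ and set

$$\begin{gathered}d=r^{-1/5},\qquad \omega_0=\frac d{8r^2}=2\varepsilon,\qquad m=\lfloor r^{1/20000}\rfloor,\qquad b=m^2,\\ \rho=b^{-4},\qquad s=b^{-6},\qquad\beta=b^{12}.\end{gathered}\tag{7}$$

Positive constants $C,c$ depend only on $\Delta$ and $w$. Every estimate is claimed for $r$ large enough and then $L$ large enough.

Divide space into unit *cells*, grouped into cubic *blocks* of side $\beta$. Fix a cell center $x_0$ at distance at least $L^{0.95}$ from the boundary. Among the cells inside the ball $B(x_0,2r)$ we single out two kinds. Below, $\bar x$ is the center of the cell and $e$ is a fixed unit vector.

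A *dipole cell* contains exactly two sites: an acceptor within $\rho/10$ of $\bar x$, and a donor at $\bar x+\rho e+\xi$ with *offset* $|\xi|\le\rho/10$. It must also pass an auxiliary independent coin toss with success probability $\exp(-|\xi|^2/2s^2)$.

A *switch* contains exactly three sites: a donor within $\rho/10$ of $\bar x+\rho e$, an acceptor at a point $A$ within $\rho/10$ of $\bar x$, and an acceptor at $A'$ with $|A'-A-de|\le d/10$. It is *primed* if $\zeta_A\in[-2,-1]$ and $\zeta_{A'}\in[1,2]$.

The *skeleton* $\mathcal K$ consists of the coin tosses and all positional data except the offsets in dipole cells. Given $\mathcal K$, these offsets are independent Gaussian vectors with variance $s^2$ per coordinate, truncated at $\rho/10$. We remove the truncation. Under a suitable coupling this changes the sample with probability at most $Cr^3e^{-cb^4}$, which will be negligible.

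Fix a smooth radial probability density $\eta$, supported in the unit ball, with $\eta(x)\ge8c_0>0$ for $|x|\le1/2$. Fix $\theta_0>0$ such that $8c_0(1/4-\theta_0)-\theta_0\max\eta\ge c_0$. A site is *exceptional* if $|\zeta_i|>K$ or another site lies within $1/K$ of it. A ball $B(y,h)$ is *regular* if it contains at most $20h^3$ sites, at most $\theta_0h^3$ of them exceptional, and $B(y,h/2)$ contains at least $h^3/4$ sites of each species.

In a region of volume $V\le N/2$, probabilities are at most $C$ times those for two unit Poisson processes. Indeed, for one species with $n$ points in the region, the relative density is $\Pr[\mathrm{Poi}(N-V)=N-n]/\Pr[\mathrm{Poi}(N)=N]\le C$.

Two sites within $1/K$ of each other share a cube in one of eight shifted grids of mesh $2/K$. If such a cube holds $n$ Poisson points, the mean of $\exp(n1_{n\ge2})$ is at most $1+CK^{-6}$. Chernoff's inequality then shows that, for a large fixed $K$, a ball fails to be regular with probability at most $Ce^{-ch^3}$. Using radii changed by $\pm1$ makes this bound simultaneous for all centers in a cell.

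Put $R_\nu=2^{\nu}\cdot4r$ and $h_\nu=2^{\nu/10000}b$ for $\nu=0,\dots,J$, where $J$ is the first index with $R_J\ge L^{0.9}$. A sample is *good* if:

1. For each $\nu$, all balls of radius $h_\nu$ centered in $B(x_0,3R_\nu)$ are regular.
2. $|\zeta_i|\le b$ in $B(x_0,4r)$, and $B(x_0,R)$ contains at most $20R^3$ sites for every $R\ge r$.
3. Every block inside $B(x_0,2r)$ contains a dipole cell, and all offsets are at most $\rho/10$.
4. All $|\zeta_i|\le L^{0.1}$, and $\sum_{r_{ij}<2}1/r_{ij}\le L^{3.1}$.

A cell is a dipole cell with Poisson probability at least $cb^{-30}$, and a block has $b^{36}$ cells. Conditions 1–3 therefore fail with probability at most $e^{-cb^2}$. Condition 4 fails with probability tending to zero as $L\to\infty$, by Gaussian tails and Markov's inequality. Thus

$$\Pr[\text{not good}]\le e^{-4b}.\tag{8}$$

Call $\mathcal K$ *admissible* if $\Pr[\text{not good}\mid\mathcal K]\le e^{-2b}$. This fails with probability at most $e^{-2b}$. For an admissible skeleton, a ball of radius $R\ge b$ centered in $B(x_0,2r)$ contains at most $CR^3$ sites outside dipole cells.

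### C. Screening

Consider a good sample, and allow each level to be altered by at most $1/2$. The words "exceptional" and "primed" refer to the unaltered levels. Let $\eta_h(x)=h^{-3}\eta(x/h)$ and $G_h=\eta_h*|x|^{-1}$. For any ground state $q$ put

$$\Phi_h(x)=\mu_0+\sum_jq_jG_h(x-x_j),\qquad \nabla^2\Phi_h=-4\pi\sum_jq_j\eta_h(x-x_j).$$

By Newton's theorem $G_h(x)=1/|x|$ for $|x|\ge h$, and $0<G_h\le\min(1/|x|,C/h)$. We shall show that

$$|\Phi_b|\le Cb^3\quad\text{on }B(x_0,4r).\tag{9}$$

The argument uses the maximum principle, in the spirit of Lieb's separation argument for jellium [13].

*Response to a large potential.* Site $i$ is occupied if $\phi_i+\mu_0>|\zeta_i|+|\Delta|$ and empty if $\phi_i+\mu_0<-|\zeta_i|-|\Delta|$. Where the $h$-balls are regular, $|\nabla^2\Phi_h|\le C$, and non-exceptional sites satisfy $|\phi_i+\mu_0-\Phi_h(x_i)|\le Ch^3$. If $\Phi_h\ge C_1h^3$ on $B(y,h)$, with $C_1$ large, all non-exceptional sites in that ball are therefore occupied. The choice of $\theta_0$ gives

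$$\Phi_h\ge C_1h^3\text{ on }B(y,h)\quad\Longrightarrow\quad\nabla^2\Phi_h(y)\ge4\pi c_0 .\tag{10}$$

The same holds for $-\Phi_h$.

*Local bound.* Suppose that $R\ge4h$, that the $h$-balls centered in $B(x,R)$ are regular, and that $|\Phi_h|\le c_0R^2/8$ on $B(x,R)$. We claim that

$$|\Phi_h(x)|\le C_2h^3 .\tag{11}$$

By symmetry assume $\Phi_h(x)>0$. The function $U=\Phi_h-c_0|\cdot-x|^2$ attains its maximum over the ball at a point $y$ with $|y-x|<R/2$. On $B(y,2h)$ the function $U(y)-U$ is nonnegative, vanishes at $y$, and has bounded Laplacian. By Harnack's inequality it is at most $Ch^2$ on $B(y,h)$. Hence $\Phi_h\ge\Phi_h(x)-Ch^2$ there. If (11) failed, (10) would give $\nabla^2U(y)\ge(4\pi-6)c_0>0$, which is impossible at a maximum.

*Largest scale.* Since $E(q)\le E(0)=0$, condition 4 bounds the Coulomb energy of the smeared charge $\sum_jq_j\eta(\cdot-x_j)$ by $CL^{3.1}$. Take $h=h_J$. The Cauchy–Schwarz inequality for the Coulomb form gives $|\Phi_h-\mu_0|\le CL^{1.55}$ on $B(x_0,2R_J)$, the extra smearing causing an error of only $Ch^2$. If $|\mu_0|>L^{1.6}$, then (10) would force $\Phi_h$ to vary by $cR_J^2\ge cL^{1.8}$ on that ball. So $|\Phi_h|\le2L^{1.6}\ll R_J^2$ there, and (11) holds on $B(x_0,R_J)$.

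*Descent.* Suppose (11) holds with $h_{\nu+1}$ on $B(x_0,2R_\nu)$. By regularity, $\Phi_{h_\nu}$ and $\Phi_{h_{\nu+1}}$ differ there by at most $Ch_\nu^2$, so $|\Phi_{h_\nu}|\le Ch_\nu^3\ll R_\nu^2$. The local bound gives (11) with $h_\nu$ on $B(x_0,R_\nu)$, with the same constant $C_2$. Induction proves (9).

We now apply (9) to a dipole cell or a switch. The potential of all charges outside the cell, plus $\mu_0$, is harmonic and bounded by $Cb^3$ on $B(\bar x,1/4)$. Its gradient is thus at most $Cb^3$ on $B(\bar x,1/8)$. Since $b^3\ll1/\rho\ll1/d$, the interactions inside the cell dominate:

- Two charged acceptors are impossible, since each would force the other to be empty.
- A charged donor with no charged acceptor would force an acceptor to be occupied.
- A charged acceptor with a neutral donor would force the donor to be empty.
- A cell with no charged site violates (5).

So the ground state lies in the set $\mathcal S$ of states in which *every dipole cell and every switch has a charged donor and exactly one charged acceptor*.

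The *hop energy* of a switch, which is the cost of moving its electron from $A$ to $A'$, is

$$\omega=\zeta_{A'}-\zeta_A+\phi^*(A)-\phi^*(A'),\tag{12}$$

where $\phi^*$ omits the two acceptors. In the ground state $|\phi^*(A)-\phi^*(A')|\le Cdb^8\ll1$. In particular, *the electron of a primed switch sits at $A$*.

## III. METHOD

Our plan is to make $b$ primed switches soft by lowering their levels $\zeta_{A'}$. There are so many ways of doing this that a ground state with no soft switch must be rare, provided that the chosen switches can be recognized afterwards. The obstacle is that the change may rearrange the ground state. This section shows that a short list of constraints prevents every such rearrangement.

### A. Near-degenerate minima

We need a multidimensional form of the isolation lemma [14], which plays the role of the Wegner and Minami estimates [15].

*Let $f(t)=\min_q(E_q+t\cdot X_q)$, where $q$ runs over a finite set. Let $t\in\mathbb R^n$, $n\le m$, be random with density at most $\kappa^n$. Suppose that $|X_q|_\infty\le\Lambda$ whenever $q$ is a minimizer at a point in the support of $t$. Fix $\mathcal E_0>0$ and $0<\lambda\le\Lambda$. Call $t$ degenerate if there are a minimizer $q^0$, states $q^1,\dots,q^n$ with excess energies $\mathcal E_1,\dots,\mathcal E_n$ at $t$, and numbers $\theta_i\in(0,1]$, such that:*

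- *$\theta_i\mathcal E_i\le\mathcal E_0$ for all $i$;*
- *the matrix $M$ with rows $\theta_i(X_{q^i}-X_{q^0})/\lambda$ has entries of modulus at most $2$, and $\|M^{-1}\|\le18m^2$.*

*Then*

$$\Pr[t\text{ is degenerate}]\le\left(Cm^8\kappa\,\mathcal E_0\Lambda/\lambda^2\right)^n .\tag{13}$$

To prove this, consider the vectors $X$ for which $f(t')\le f(t)+X\cdot(t'-t)+\mathcal E_0$ for all $t'$. They form a convex set. It contains $X_{q^0}$, and also $X_{q^0}+\theta_i(X_{q^i}-X_{q^0})$, as one sees by averaging the upper bounds on $f(t')$ given by $q^0$ and $q^i$. The standard simplex contains a ball of radius $1/(2m^{3/2})$. So for degenerate $t$ the set contains a ball of radius $\alpha=\lambda/(36m^{7/2})$, with a center $X(t)$ satisfying $|X(t)|_\infty\le3\Lambda$. Consequently

$$f(t')\le f(t)+X(t)\cdot(t'-t)-\alpha|t'-t|+\mathcal E_0 .$$

If $t'$ is also degenerate and $|X(t)-X(t')|\le\alpha/2$, we add the same inequality with $t$ and $t'$ exchanged and obtain $|t-t'|\le4\mathcal E_0/3\alpha$. The possible centers are covered by $(C\sqrt n\Lambda/\alpha)^n$ sets of diameter $\alpha/2$. Each corresponds to a set of points $t$ of volume at most $(4\mathcal E_0/3\alpha)^n$. This proves (13).

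The matrix $M$ will be supplied by the maximal-volume principle [16], in the following form.

*Let an $m\times m$ matrix have, in modulus, all entries at most $2$, diagonal entries at least $1/2$, and entries below the diagonal at most $m^{-4}$. Then it has an $n\times n$ submatrix, $n\ge m/2$, whose inverse has norm at most $18m^2$.*

First replace the entries below the diagonal by zero, and choose the square submatrix that maximizes $|\det|\,(9m)^n$. The whole matrix gives at least $(9m/2)^m$. By Hadamard's inequality, a size $n<m/2$ gives at most $(18m^{3/2})^{m/2}$, which is smaller. Hence $n\ge m/2$. Maximality and Cramer's rule bound the entries of the inverse by $9m$, and its norm by $9m^2$. Restoring the small entries is a perturbation of norm at most $m^{-3}$, which at most doubles this bound.

### B. Dangerous excitations

Fix an admissible skeleton and one of the two balls $B(x_0\pm re,r/100)$. In this ball choose $b$ *boxes*, which are cubes of side $\lfloor r/b\rfloor$ made of cells, at mutual distances at least $r/b$. A *selection* $T$ consists of one switch from each box. It is primed if all its switches are.

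Let $\mathcal S_T\subset\mathcal S$ contain the states in which every switch $a\in T$ has its electron at $A_a$. Let $q^T$ minimize $E$ on $\mathcal S_T$. If the sample is good and $T$ is primed, $q^T$ is the ground state. An *excitation* is a difference $\delta=q-q^T$ with $q\in\mathcal S_T$, and its energy is $\mathcal E(\delta)=E(q)-E(q^T)$. Neither $q^T$ nor $\mathcal E$ depends on the levels in the cells of $T$.

An excitation changes the hop energy of $a\in T$ by $d\,v_a(\delta)$, where

$$v_a(\delta)=\frac1d\sum_j\delta_j\left(\frac1{|A_a-x_j|}-\frac1{|A_a'-x_j|}\right).$$

For $\beta\le\ell\le r$, let $v_a^\ell$ be the same linear functional with the kernel $\eta_\ell*G_b$ in place of $1/|x|$. It is defined on states as well as excitations. By (9), the ground states of Sec. II C satisfy

$$|v_a^\ell(q)|\le Cb^3/\ell .\tag{14}$$

Put $F(\delta)=\max_{a\in T}|v_a(\delta)|$ and $F_0=\omega_0/4d=1/(32r^2)$. We call $\delta$ *dangerous* if

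$$F(\delta)\ge F_0\qquad\text{and}\qquad\mathcal E(\delta)\le bd\,F(\delta).\tag{15}$$

Let $F_1$ be the number of the form $2^iF_0$ in $[b^{37},2b^{37})$. For a dangerous $\delta$, let $\hat F$ be the largest number of this form not exceeding $\min(F,F_1)$, and set

$$\ell=\max(\beta,\hat F^{-4/11}).\tag{16}$$

Note that $\ell\le Cr^{8/11}$. We assign to $\delta$ a *pin* of one of two types.

*Site pin.* If $F<F_1$ and $\delta_j\ne0$ at some site $j$ within $2\ell$ of some $A_a$, $a\in T$, the pin is such a site. Here $\mathcal E(\delta)\le2bd\hat F$. An excitation $\delta'$ *evades* this pin if $\delta'_j=0$.

*Field pin.* Otherwise the pin is the pair $(a,\hat F)$, where $a$ attains the maximum $F$. If $F<F_1$, Newton's theorem gives $v^\ell_{a'}(\delta)=v_{a'}(\delta)$ for all $a'\in T$. If $F\ge F_1$, then $\ell=\beta$, and the two differ by at most $C\beta^3\le F/2$, because only the sites within $2\beta$ contribute to the difference, each by at most $C$. In both cases $\theta=\hat F/F$ satisfies

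$$\theta\mathcal E(\delta)\le bd\hat F,\qquad\theta|v_a^\ell(\delta)|\ge\hat F/2,\qquad\theta|v^\ell_{a'}(\delta)|\le2\hat F\quad(a'\in T).\tag{17}$$

An excitation $\delta'$ *evades* this pin if $|v_a^\ell(\delta')|\le4\tau$, where $\tau=\hat F/(4m^4)$.

The *class* of a pin is its type together with $\hat F$. There are at most $C\log r$ classes.

Start with an empty list. As long as some dangerous excitation evades all listed pins, choose one by a fixed rule and append its pin. Call $T$ *tame* if this process stops before any class has $m$ pins. A tame selection thus has a list of at most $Cm\log r$ pins that no dangerous excitation evades completely.

### C. Probability of a long list

We shall prove, for every admissible skeleton and every selection, that

$$\Pr[T\text{ is not tame}\mid\mathcal K,\ T\text{ primed}]\le e^{-m}.\tag{18}$$

All probabilities in this subsection carry this conditioning. The sample still fails to be good with probability at most $e^{-2b}$. Indeed, the acceptors of a switch are exceptional in any case, so a good sample stays good when their levels are replaced by numbers in $[-2,2]$.

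Suppose one class acquires $m$ pins. Form the matrix whose rows are the corresponding excitations and whose columns are these pins, both in order of appearance. For site pins the entries are the changes of $|q_j|$. For field pins they are $\theta v_a^\ell(\delta)/\hat F$. Each excitation evades the earlier pins, so with (17) the matrix has the form considered in Sec. III A. We obtain $n\in[m/2,m]$ pins and $n$ excitations whose matrix satisfies $\|M^{-1}\|\le18m^2$. We bound the probability of this event for each $n$-tuple of pins.

*Site pins.* There are at most $(Cb\ell^3)^n$ tuples. Condition on everything except the $n$ levels of the tuple. Apply (13) on $\mathcal S_T$, with $t$ equal to these levels, $X_q$ the vector of the corresponding $|q_j|$, and

$$\lambda=\Lambda=1,\qquad\kappa=1/w,\qquad\mathcal E_0=2bd\hat F.$$

By (16), $d\hat F\ell^3\le d\max(F_0^{-1/11},2b^{73})\le Cr^{-1/55}$. The sum over tuples is therefore at most

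$$(Cb^6d\hat F\ell^3)^n\le(Cb^6r^{-1/55})^n .\tag{19}$$

*Field pins.* Fix switches $a_1,\dots,a_n\in T$. Put $P=\ell^{3/2}b^{-37}$, and for $t\in[0,1]^n$ add to the energy the term

$$P\sum_\nu t_\nu v^\ell_{a_\nu}(q)=\sum_iq_iW_t(x_i).\tag{20}$$

Since $|W_t|\le CmP\ell^{-2}\le1/2$, this is an alteration of the levels allowed in Sec. II C. For a good sample the minimizers on $\mathcal S_T$ are therefore ground states and obey (14). Apply (13) with $t$ uniform on the cube, $X_q=(Pv^\ell_{a_\nu}(q))_\nu$, and

$$\lambda=P\hat F,\qquad\Lambda=Pb^{50}/\ell,\qquad\mathcal E_0=bd\hat F.$$

Here $\lambda\le\Lambda$ because $\hat F\ell\le2b^{49}$. The degenerate points of the cube then have volume at most

$$\left(\frac{Cb^{92}d}{\hat F\ell^{5/2}}\right)^n\le(Cb^{92}r^{-1/55})^n\le r^{-n/120}.\tag{21}$$

What we need is the probability that the single point $t=0$ is degenerate. To pass from (21) to this, we imitate the term (20) by a small shift of the disorder. Such shifts are familiar from the work of Aizenman and Wehr [17]. Here the shift is made mainly through the dipole cells.

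Write the difference of kernels in $v_a^\ell$ as an integral along the segment $A_aA_a'$. This gives

$$W_t(x)=\int\mathbf p_t(y)\cdot\nabla_y\frac1{|y-x|}\,dy,\qquad|\mathbf p_t|\le p_0\sum_\nu1_{B(A_{a_\nu},2\ell)},\qquad p_0=CP\ell^{-3}.$$

In each block that meets the support of $\mathbf p_t$, take one dipole cell, chosen from the skeleton, and displace its donor by $u=\int_{\rm block}\mathbf p_t$. The vector of all displacements has Euclidean norm at most

$$Cmp_0\beta^3(\ell/\beta)^{3/2}\le s.$$

These donors are charged throughout $\mathcal S_T$. Let $\tilde W_t$ be the change in their potential.

Suppose the offsets are at most $\rho/10$, and let $x$ be a site outside the dipole cells. It is at distance at least $1/4$ from every displaced donor. Consider a block on which $|\mathbf p_t|\le p$, at distance $R$ from $x$. It contributes to $|W_t(x)-\tilde W_t(x)|$ at most $Cp\beta^3$ if $R\le4\beta$. If $R>4\beta$ the dipole terms cancel, and it contributes at most $Cp\beta^4/R^3$. Summing over blocks, and using $\log\ell\le\beta^2$, we find

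$$|W_t(x)-\tilde W_t(x)|\le Cp_0\beta^3\sum_\nu\left(1+|x-A_{a_\nu}|/\ell\right)^{-3}.$$

As a vector indexed by these sites, the difference has norm at most $Cmp_0\beta^3\ell^{3/2}\le C/m\le w$.

We now add $\sigma_i(W_t-\tilde W_t)(x_i)$ to the level of every site outside the dipole cells and the cells of $T$. If some offset exceeds $\rho/10$, we leave the levels unchanged. Let $\Omega_t$ be the sample obtained from $\Omega$ by the displacements and this change of levels.

If $\Omega$ is good, the energy of $\Omega_t$ on $\mathcal S_T$ equals that of $\Omega$ plus (20), up to a constant. The functionals $v_a^\ell$ also change only by constants. So $0$ is degenerate for $\Omega_t$ exactly when $t$ is degenerate for $\Omega$. Let $\mathcal D$ be the set of samples for which $0$ is degenerate. By (21),

$$\int_{[0,1]^n}\Pr[\Omega_t\in\mathcal D]\,dt\le e^{-2b}+r^{-n/120}.$$

The map $\Omega\mapsto\Omega_t$ shifts the Gaussian offsets by a fixed vector, and the Gaussian levels by a vector that depends only on the offsets. In units of the standard deviations, each shift has norm at most one. The Gaussian change-of-variables formula and the Cauchy–Schwarz inequality give $\Pr[\Omega\in\mathcal D]^2\le\exp(2)\Pr[\Omega_t\in\mathcal D]$ for every $t$. Summing over the at most $b^n$ tuples, we obtain the bound

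$$C\left[b^me^{-b}+(br^{-1/240})^n\right].\tag{22}$$

Since $n\ge m/2$ and $b=m^2\le r^{1/10000}$, both (19) and (22) are at most $e^{-2m}$. Summing over $n$ and over the classes proves (18).

## IV. RESULTS

### A. Soft dipoles

Call a switch *soft* in a given state if its electron is at $A$ and its hop energy is at most $\omega_0$. Let $\mathcal B$ be the event that no switch in the $b$ boxes is soft in the ground state. We shall prove that

$$\Pr[\mathcal B]\le9e^{-m}.\tag{23}$$

A cell is a switch with Poisson probability at least $c\rho^6d^3$, and a switch is primed with a fixed probability $\pi_0>0$. By Chernoff's inequality, the following holds except with probability $e^{-b}$: each box contains at least $r^3d^3b^{-28}$ switches, and a fraction at least $(1-1/b)\pi_0$ of them is primed. Call this event $\mathcal A$.

Let $Y$ be the number of primed selections and $\bar Y$ its mean given $\mathcal K$. On $\mathcal A$, for any fixed $c>0$,

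$$Y\ge\bar Y/4,\qquad\bar Y(c\omega_0)^b\ge(c'r^{1/5}b^{-28})^b\ge e^b .\tag{24}$$

Fix all positions, with an admissible skeleton. Let $\mathcal Z_T$ be the set of level vectors $\zeta$ for which the sample is good, $\mathcal B$ holds, and $T$ is primed and tame. For such $\zeta$, the ground state is $q^T$.

Form $\mathcal Z_T'$ by taking any $\zeta\in\mathcal Z_T$ and replacing the levels $\zeta_{A'_a}$, $a\in T$, by any values for which the hop energies $\omega_a$ in $q^T$ lie in $[\omega_0/2,\omega_0]$. By (12), each new value ranges over an interval of length $\omega_0/2$ inside $[-3,0]$. These intervals depend only on the levels that are not replaced. Fubini's theorem gives

$$\Pr[\mathcal Z'_T]\ge(c\omega_0)^b\Pr[\mathcal Z_T].\tag{25}$$

We show that a vector $\zeta'\in\mathcal Z_T'$, together with a short record, determines $T$. The record is the list of pins, each turned into a constraint on a state $q\in\mathcal S$:

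- For a site pin we record $j$ and $q_j^T$, and require $q_j=q_j^T$.
- For a field pin we record $a$, $\hat F$, and a multiple $v_*$ of $\tau$ within $\tau$ of $v_a^\ell(q^T)$. We require $|v_a^\ell(q)-v_*|\le2\tau$.

By (14), each entry has at most $r^7$ possible values. The number of records is thus at most $\exp(Cm\log^2r)\le e^{b/2}$.

The state $q^T$ satisfies the constraints. Let $q\in\mathcal S$ be any state that does, and let $T'\subset T$ be the set of switches with their electron at $A'$ in $q$. Moving these electrons back gives a state $q^T+\delta\in\mathcal S_T$.

This does not affect any pinned site, and it changes each $v_a^\ell$ by at most $Cbd\ell^{-3}$. That is less than $\tau$, because $\tau\ell^3\ge\hat F^{-1/11}/4b^2\ge cb^{-6}$. Hence $\delta$ evades all the pins, and it is not dangerous.

Two hops in different boxes interact with energy at most $Cd^2b^3/r^3\le\omega_0/8b$. With the levels $\zeta'$ we therefore have

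$$E(q)-E(q^T)\ge\mathcal E(\delta)+|T'|\left[\tfrac38\omega_0-dF(\delta)\right].\tag{26}$$

Since (15) fails, either $dF<\omega_0/4$ or $\mathcal E>bdF$. In both cases the right side is positive unless $q=q^T$.

So $q^T$ is the unique minimizer, for the levels $\zeta'$, among the states of $\mathcal S$ that satisfy the recorded constraints. The switches outside $T$ have unchanged hop energies in $q^T$, and by $\mathcal B$ none of those in the boxes is soft. Thus $T$ is recovered as the set of soft switches of $q^T$ in the boxes.

It follows that each $\zeta'$ lies in at most $e^{b/2}$ of the sets $\mathcal Z_T'$. Sum (25) over $T$ and average over the offsets. For an admissible skeleton compatible with $\mathcal A$, (24) gives

$$\sum_T\Pr[\mathcal Z_T\mid\mathcal K]\le e^{b/2}(c\omega_0)^{-b}\le\bar Ye^{-b/2}.$$

Every primed selection is either tame or not. Counting primed selections and using (18), we get

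$$\frac{\bar Y}4\Pr[\mathcal B\cap\mathcal A\cap\text{good}\mid\mathcal K]\le\bar Ye^{-b/2}+\bar Ye^{-m}.$$

Bad samples, inadmissible skeletons, the failure of $\mathcal A$, and the removal of the truncation have total probability at most $Ce^{-b}$. This proves (23).

### B. The gap

Apply (23) to both balls $B(x_0\pm re,r/100)$. Except with probability $18e^{-m}$, each contains a soft switch. Suppose that this is so, and that the cell at $x_0$ contains an $\varepsilon$-soft site at a point $z$.

The electron transfer between this site and its partner in the definition of softness costs at most $2\varepsilon=\omega_0$. By (5) the partner is at distance at least $1/2\varepsilon\gg r$.

If the site at $z$ is empty, it receives the electron. Combine this transfer with the hop of the soft switch near $x_0+re$. The hop moves an electron away from $z$, and its interaction with the added electron is

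$$\frac1{|A'-z|}-\frac1{|A-z|}\le-\frac d{2r^2}=-4\omega_0 .$$

Its interaction with the change of charge on the partner is at most $Cd\varepsilon^2\le\omega_0$. The total change of energy is at most $\omega_0+\omega_0-4\omega_0+\omega_0<0$, which is impossible in the ground state.

If the site at $z$ is occupied, it loses the electron. The soft switch near $x_0-re$ moves an electron toward $z$ and gives the same contradiction.

The cell therefore contains an $\varepsilon$-soft site with probability at most $18e^{-m}$. The number of sites in a cell has a bounded second moment, so the mean number of soft sites in it is at most $Ce^{-m/2}$. Cells within $L^{0.95}$ of the boundary make up a vanishing fraction of the sample. Hence

$$I(\varepsilon)\le Ce^{-m/2},\qquad m=\left\lfloor(16\varepsilon)^{-1/44000}\right\rfloor,\tag{27}$$

which implies (3).

## V. DISCUSSION

Equation (3) excludes an asymptotic law $g(\varepsilon)\propto|\varepsilon-\mu|^\gamma$ with any finite $\gamma$, on either side of $\mu$, for donors and for acceptors. For $w>0$, neither the $\Delta$-dependent exponents of Ref. [5] nor the ES exponent can describe the limit $\varepsilon\to\mu$ in three dimensions. The ES upper bound, which Ref. [5] questioned, holds in integrated form and is far from saturated. Three remarks delimit this conclusion.

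First, the result concerns exact ground states and asymptotically small energies. It does not contradict the data of Ref. [5], which were obtained for one-electron-stable states and fitted at $0.4\lesssim|\varepsilon-\mu|\lesssim0.8$. The contradiction in Sec. IV B uses a two-electron move, against which those states were not tested. Our threshold $\varepsilon_0$ is far too small to be of experimental use, and the power in (3) is far below the predicted values [9,10]. The bound concerns bare one-electron energies, so it does not affect the ES hopping law, which is attributed to dressed excitations [11].

Secondly, $w$ may be arbitrarily small, but we have not treated $w=0$. The spread of levels is used to tune the switches, to control the site pins, and to absorb the error $W_t-\tilde W_t$.

Finally, the argument is specific to three dimensions. The effective number of switches with hop energy below $d/r^2$ is $r^3d^3\cdot d/r^2=rd^4$, up to powers of $b$. The chance that a rearrangement interferes with one of them is at most $dr^{2/11}$, with the same accuracy. The proof works because $r^{-1/4}\ll d\ll r^{-2/11}$ can be satisfied. In two dimensions the first number is $d^3\ll1$, and we obtain no bound.

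## VI. SUMMARY

We have studied the exact ground state of the three-dimensional donor-acceptor model with finite charge transfer energy and an arbitrarily small Gaussian spread of the impurity levels. A maximum principle bounds the smoothed potential uniformly in the sample size. A convexity estimate then shows that only few independent many-electron rearrangements can couple to a chosen set of compact dipoles. As a result, every large region contains a soft dipole, except with stretched-exponentially small probability. These dipoles destabilize the sites near the Fermi energy, and the integrated DOE obeys the bound (3) for every $\Delta$.
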